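# Non-uniqueness of finite-energy solutions of the three-dimensional Cahn–Hilliard–Darcy and Cahn–Hilliard–Stokes–Darcy systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finite-energy weak solutions of the three-dimensional Cahn–Hilliard–Darcy (Hele-Shaw) system are not unique. The same holds for the Cahn–Hilliard–Stokes–Darcy system of karstic flow. There is no forcing, the coefficients are constant, and the solutions are bounded and satisfy the energy equality. They show that the exponent $8/3$ in the weak–strong uniqueness theorem of Han, Wang and Wu is sharp. Adding inertia to Darcy's law restores uniqueness.

## 1. Introduction

### The equations

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain. It is divided by an interface $\Gamma$ into connected Lipschitz domains $\Omega_m$ (porous medium) and $\Omega_c$ (conduit). We assume that $\Gamma_c=\partial\Omega_c\setminus\Gamma$ has positive area, or that $\Omega_c=\emptyset$. Put
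$$\mathbf H=\{u\in L^2(\Omega):\operatorname{div}u=0,\ u\cdot n|_{\partial\Omega}=0\},\qquad \mathbf V=\{u\in\mathbf H:u|_{\Omega_c}\in H^1,\ u|_{\Gamma_c}=0\},$$
$$a(u,v)=2\nu(\mathbb Du,\mathbb Dv)_c+\alpha_0\int_\Gamma u_{c,\tan}\cdot v_{c,\tan}+\mathrm{Pe}^{-1}(u,v)_m .$$
Here $\mathbb D$ is the symmetric gradient, $\nu,\mathrm{Pe}>0$ and $\alpha_0\ge0$. The system is
$$\partial_t\varphi+u\cdot\nabla\varphi=\Delta\mu,\qquad \mu=-\Delta\varphi+F'(\varphi),\qquad \partial_n\varphi=\partial_n\mu=0,\tag{1.1}$$
$$\tfrac{d}{dt}\big[\varpi_c(u,v)_c+\varpi_m(u,v)_m\big]+a(u,v)=(\mu\nabla\varphi,v)\qquad(v\in\mathbf V).\tag{1.2}$$
Constant mobility, viscosity and isotropic permeability reduce to this form after rescaling time.

For $\varpi_m=0$ this is the Cahn–Hilliard–Stokes–Darcy system of [2, 3]. If also $\Omega_c=\emptyset$, it is the Cahn–Hilliard–Darcy system, with $u=\mathrm{Pe}\,(\mu\nabla\varphi-\nabla p)$. The case $\varpi_c,\varpi_m>0$ is the inertial variant whose discretization is analysed in [1].

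For the quartic potential $F=c(\varphi^2-1)^2$, a *finite-energy weak solution* satisfies the energy inequality and has
$$\varphi\in L^\infty_tH^1\cap L^2_tH^3,\qquad \mu\in L^2_tH^1,\qquad u\in L^2_t\mathbf V.$$

### Previous results

For the Cahn–Hilliard–Darcy system:

- Global weak solutions exist for the quartic potential [4] and for the logarithmic potential [7, 8].
- In two dimensions they are unique (Giorgini–Grasselli–Wu [7], Giorgini [8]).
- In three dimensions, unique strong solutions are known locally in time, or for data that are small or close to a minimizer [5–8]. See [9] for a recent account.

For the Stokes–Darcy coupling with $\varpi_m=0$, Han, Wang and Wu [3, Theorems 2.1 and 2.2] proved global existence of finite-energy weak solutions. They also proved uniqueness provided one solution satisfies
$$\varphi\in L^{8/3}(0,T;H^3),\qquad u\in L^{8/3}(0,T;\mathbf V).\tag{1.3}$$
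To my knowledge, uniqueness of weak solutions in three dimensions has remained open for both systems.

### New results

**Theorem 1.** *There are a radial function $\Phi_0\in L^\infty(\mathbb R^3)\cap C^\infty(\mathbb R^3\setminus\{0\})$, with $|\nabla\Phi_0|\le C/|x|$, and a constant $C_*$ with the following property.*

*Let $\varpi_m=0$, $\varpi_c\ge0$ and $0\in\Omega_m$. Let $\chi$ be a smooth radial cutoff, $0\le\chi\le1$, supported in a closed ball in $\Omega_m$ and equal to $1$ near $0$. Let $\bar\varphi\in C^\infty(\overline\Omega)$ satisfy $\partial_n\bar\varphi=\partial_n\Delta\bar\varphi=0$. Assume that $F$ is smooth near the interval*
$$[\min\bar\varphi-C_*\mathrm{Pe}^{-1/2},\ \max\bar\varphi+C_*\mathrm{Pe}^{-1/2}].$$
*Then for some $T>0$ there are pairwise distinct weak solutions $(\varphi_s,u_s)$, $s\in[-1,1]$, of (1.1)–(1.2) on $[0,T]$ with the same data*
$$\varphi_s(0)=\bar\varphi+\mathrm{Pe}^{-1/2}\chi\Phi_0,\qquad \varpi_cu_s(0)|_{\Omega_c}=0.$$
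*Each $\varphi_s$ is bounded and belongs to $C([0,T];H^1)$. Each solution satisfies the energy equality and*
$$\|\varphi_s(t)\|_{H^3}+\|u_s(t)\|_{\mathbf V}\le Ct^{-3/8}.\tag{1.4}$$

This has three consequences.

1. For the quartic potential, uniqueness fails for all values of the constant coefficients. The data of non-uniqueness are dense in $H^1(\Omega)$, since the admissible $\bar\varphi$ are dense and $\|\chi(\cdot/\rho)\Phi_0\|_{H^1}=O(\rho^{1/2})$.
2. For the logarithmic potential, uniqueness fails whenever $\mathrm{Pe}>C_*^2$, even among solutions uniformly separated from $\pm1$.
3. By (1.4), condition (1.3) cannot be weakened to $L^p$ with $p<8/3$, or even to weak $L^{8/3}$.

The existence theorems above continue these solutions to global weak solutions. The datum has one singular point. We make no claim about blow-up from smooth data.

The inertial model of [1] behaves differently, as a short energy estimate shows.

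**Proposition 2.** *If $\varpi_c,\varpi_m>0$ and $F$ is quartic, finite-energy weak solutions of (1.1)–(1.2) are unique.*

### Method

We derive non-uniqueness from the linear instability of a scale-invariant solution. This strategy is due to Jia and Šverák [10]. It was carried out for forced Euler and Navier–Stokes flows by Vishik [11] and by Albritton, Brué and Colombo [12], who also localized it to bounded domains. For unforced Navier–Stokes constructions, including cascades across scales, see [13, 14].

The main task is to find an unstable solution of our unforced problem. A radial $\varphi$ exerts a gradient force, so radial solutions of $\partial_t\Phi+\Delta^2\Phi=0$ solve the system with $F=0$ exactly. We choose $\Phi_0$ to oscillate rapidly on thin spherical shells of radii $\Lambda^n$, $n\in\mathbb Z$.

Where a shell is compressed, its oscillations decay faster. Its tension then drops, and it is compressed further. Each shell therefore amplifies strain, and the pressure passes the strain to the next shell. After homogenization the amplifier is an order-preserving system of ODEs, which can be estimated by hand.

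## 2. The linearized problem

Write $Q(\varphi,\psi)=-\Delta\varphi\nabla\psi$, and let $\mathbb P$ be the Leray projector on $\mathbb R^3$. Let $\Phi_0$ be real, radial and smooth off the origin, with $\Phi_0(\Lambda x)=\Phi_0(x)$ for some $\Lambda>1$. The kernel of $e^{-\Delta^2}$ is Schwartz, so $\Phi=e^{-t\Delta^2}\Phi_0$ satisfies
$$|\nabla^j\Phi|\le C_j(|x|+t^{1/4})^{-j},\qquad j\ge0.\tag{2.1}$$
Consider
$$\partial_t\psi+\Delta^2\psi+L(t)\psi=g,\qquad L\psi=\nabla\Phi\cdot\mathbb P\big(Q(\psi,\Phi)+Q(\Phi,\psi)\big).\tag{2.2}$$
By (2.1) and Rellich's theorem, $L(t):H^3\to L^2$ is compact. Duhamel's formula gives a propagator $\mathcal U(t,s)$ on $L^2$. On compact time intervals in $(0,\infty)$ it satisfies $\|\mathcal U(t,s)\|_{L^2\to H^3}\le C(t-s)^{-3/4}$.

Define the monodromy operator
$$M\psi=(\mathcal U(\Lambda^4,1)\psi)(\Lambda\,\cdot).$$
It is a compact perturbation of the operator obtained with $L=0$, whose norm is at most $\Lambda^{-3/2}$. Hence its spectrum in $|z|>\Lambda^{-3/2}$ consists of isolated eigenvalues.

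**Theorem 3.** *One can choose $\Lambda$ and $\Phi_0$ so that $M$ has an eigenvalue in the disc $\mathcal D=\{|z+4|\le2\}$.*

Sections 2–5 prove this. Call $\psi$ a *Floquet solution* with multiplier $z$ if $\psi(\Lambda x,\Lambda^4t)=z\psi(x,t)$.

Suppose that $z\notin\operatorname{spec}M$, and that $g\in L^\infty_{\rm loc}L^2$ satisfies $g(\Lambda x,\Lambda^4t)=z\Lambda^{-4}g(x,t)$. Then (2.2) has a unique Floquet solution. It lies in $C((0,\infty);H^3)$ and is determined by
$$\psi(1)=(z-M)^{-1}\Big(\int_1^{\Lambda^4}\mathcal U(\Lambda^4,s)g(s)\,ds\Big)(\Lambda\,\cdot).\tag{2.3}$$

In proving Theorem 3 we replace $\Delta^2$ by $\varepsilon^4\Delta^2$, both in (2.2) and in the definition of $\Phi$. The substitution $x=\varepsilon x'$, $\Phi\mapsto\varepsilon^{-2}\Phi$ restores $\varepsilon=1$ and conjugates the monodromy operators.

### Reduction to one space variable

Let $r=|x|$, and let $\omega$ be a normalized spherical harmonic of degree two. Write
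$$\nabla\Phi=xb/\sqrt6,\qquad \psi=rv(r,t)\omega,\qquad \Delta_5=\partial_r^2+\tfrac4r\partial_r,\qquad D=-\Delta_5+\tfrac4{r^2}.$$
Then $\Delta(xb)=x\Delta_5b$ and $-\Delta\psi=r(Dv)\omega$. In particular, $b_t=-\varepsilon^4\Delta_5^2b$.

Up to a gradient, $Q(\psi,\Phi)+Q(\Phi,\psi)$ equals
$$-\Delta\psi\nabla\Phi+\psi\nabla\Delta\Phi=xq,\qquad q=r\omega(bDv+v\Delta_5b)/\sqrt6.$$
Moreover,
$$-\Delta\big(x\cdot\mathbb P(xq)\big)=x\cdot\operatorname{curl}\operatorname{curl}(xq)=-\Delta_{S^2}q=6q.$$
Therefore $L\psi=r\omega\, bD^{-1}(bDv+v\Delta_5b)$.

This class of $\psi$ is thus invariant under $M$. It is also invariant under $(z-M)^{-1}$ for $|z|>\Lambda^{-3/2}$, because the resolvent set there is connected.

Let $\|\cdot\|$ be the norm of $L^2(r^4dr)$. Let $X$ be the completion of $C_c^\infty(0,\infty)$ under
$$\|U\|_X^2=\|U'\|^2+4\|U/r\|^2=\|\nabla(rU\omega)\|_{L^2(\mathbb R^3)}^2.$$
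For a forcing $g=-\alpha r\omega bH$, with $\alpha\in\mathbb C$ and $H(t)\in X$, equation (2.2) becomes
$$v_t+\varepsilon^4D^2v=-bU,\qquad D(U-\alpha H)=-r^{-4}(r^4W)'+4Y/r^2,\tag{2.4}$$
where
$$W=bv'-b'v,\qquad Y=bv.$$
Testing the second equation with $U-\alpha H$ gives
$$\|U-\alpha H\|_X\le\|W\|+2\|Y/r\|.\tag{2.5}$$
The Green function of $D$ is $\frac15\min(r,\rho)\max(r,\rho)^{-4}$. Consequently
$$U=\alpha H+\tfrac15r^{-4}\mathcal A+\tfrac45r\mathcal B,\qquad J:=U'-W=\alpha H'-\tfrac45r^{-5}\mathcal A+\tfrac45\mathcal B,\tag{2.6}$$
where
$$\mathcal A=\int_0^r(\rho^4W+4\rho^3Y)\,d\rho,\qquad \mathcal B=\int_r^\infty(\rho^{-2}Y-\rho^{-1}W)\,d\rho.$$

## 3. The amplifier

In this section $\kappa$ is large and all constants are absolute. Put $k(t)=\kappa e^{-2t}$ and $d_i=(2i+1)^4-1$.

For $Z=(Z_0,Z_1,\dots)\in\ell^\infty$, set $X_0=Z_0$ and $X_j=jZ_j$ for $j\ge1$. Define
$$(AZ)_0=\tfrac12(Z_1-Z_0),\qquad (AZ)_j=\frac{X_{j-1}-2X_j+X_{j+1}}{4j},$$
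$$(NZ)_0=0,\qquad (NZ)_j=8Z_0+\sum_{i=1}^{j-1}d_i(Z_i-Z_{i+1}).$$
We will see that a shell subjected to the input $J$ obeys
$$\dot Z=(kA+N)Z+Je_0,\qquad e_0=(1,0,0,\dots).\tag{3.1}$$

We have $\|A\|\le2$, and $A+\frac12$ preserves positivity. The matrix $N$ is lower triangular, and for $j\ge1$
$$(e^{tN}Z)_j=8tZ_0+\sum_{i=1}^{j-1}(e^{-d_{i-1}t}-e^{-d_it})Z_i+e^{-d_{j-1}t}Z_j.$$
So $e^{tN}$ preserves positivity and has norm $1+8t$.

Componentwise Duhamel iteration defines the propagator $\mathcal P(t,s)$ of $kA+N$. Gronwall's inequality gives $\|\mathcal P(t,s)\|\le(1+8(t-s))e^{5k(s)}$. Iterating with $A+\frac12$ instead of $A$ gives
$$\mathcal P(t,s)\ge e^{-\frac12\int_s^tk}\,e^{(t-s)N}\ge0.\tag{3.2}$$
The same iteration proves the comparison principle for locally bounded sub- and supersolutions. It also applies to the rows $j\ge1$ alone, with $Z_0$ treated as a source.

Since $\dot Z_0=\frac k2(Z_1-Z_0)$ is integrable in time, we can define positive linear functionals
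$$\ell_s(Z)=\lim_{t\to\infty}(\mathcal P(t,s)Z)_0.$$
They satisfy $\ell_s=\ell_t\mathcal P(t,s)$. With $\mathbf 1=(1,1,\dots)$, put
$$\tau(s)=\ell_s(\mathbf 1),\qquad K(t,s)=k(t)(A\mathcal P(t,s)e_0)_0\,1_{t\ge s},$$
$$G=\int_0^\infty K(t,0)\,dt=\ell_0(e_0)-1.$$

**Lemma 4.** *The function $\tau$ is nonincreasing and at least $1$. Moreover,*
$$e^{\kappa^{1/4}}\le\tau(0)\le C\kappa G,\tag{3.3}$$
$$\tau(t)|K(t,s)|\le C\kappa^3(1+t)e^{-2t}\tau(s),\tag{3.4}$$
$$\|K(\cdot,s)-K(\cdot,0)\|_{L^1}\le C\kappa^4s\,\tau(0).\tag{3.5}$$

*Proof.* We have $(kA+N)\mathbf 1=(0,8+k/4,8,8,\dots)$. Hence
$$\mathbf 1\le\mathcal P(t,s)\mathbf 1\le e^{(8+\kappa)(t-s)}\mathbf 1,$$
which proves the first sentence. By (3.2), $\mathcal P(s+1/\kappa,s)e_0\ge\mathbf 1/\kappa$. Thus
$$\tau(s)\le e^2\tau(s+1/\kappa)\le e^2\kappa\,\ell_s(e_0).\tag{3.6}$$

*Proof of (3.3).* Let $p=\lfloor\kappa^{1/4}\rfloor$ and $q_j=(1-j/p)_+^2$. Define $S_0=1$ and $S_j=4/p+q_j/j$ for $j\ge1$. We claim that
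$$(kA+N)S\ge2pS\qquad\text{whenever }k\ge4p^3.$$
Row $0$ is at least $k/p\ge2p$. For $j\ge1$ the sequence $S_j$ is nonincreasing, so $(NS)_j\ge8=2p\cdot4/p$. The second difference of $q$ equals $2/p^2$ for $1\le j<p$ and is nonnegative for $j\ge p$. Hence $k(AS)_j\ge2pq_j/j$, and the claim follows.

For large $\kappa$ we have $k\ge4p^3$ on $[0,1]$. Since $\frac4p\mathbf 1\le S\le2\cdot\mathbf 1$, comparison gives $\mathcal P(1,0)\mathbf 1\ge\frac2pe^{2p}\mathbf 1$. Together with (3.6), this proves (3.3).

*Proof of (3.4).* Let $Z(t)=\mathcal P(t,s)\mathbf 1$. For $s\le\sigma\le t$, positivity and (3.6) give
$$\tau(t)Z_0(\sigma)\le e^2\kappa\,\ell_\sigma(e_0)Z_0(\sigma)\le e^2\kappa\,\ell_\sigma(Z(\sigma))=e^2\kappa\,\tau(s).$$
Comparison in the rows $j\ge1$ gives $Z_j(t)\le1+(8+\kappa)\int_s^tZ_0$. Hence
$$\tau(t)\|\mathcal P(t,s)\|\le C\kappa^2(1+t)\tau(s),\tag{3.7}$$
which implies (3.4).

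*Proof of (3.5).* For $s\ge1/\kappa$ this follows from (3.4). Let $s\le1/\kappa$. The interval $t<s$ contributes at most $C\kappa s$. For $t\ge s$, apply (3.7) to the vector $\mathcal P(s,0)e_0-e_0$, whose norm is at most $C\kappa s$. ∎

## 4. Oscillating shells

Define $\Lambda$, $h$ and $I$ by
$$\Lambda=\kappa^4,\qquad \log(1+h)=5\Lambda^5/G,\qquad I=[1,1+h].\tag{4.1}$$
By (3.3), $h$ and $1/G$ decay faster than any power of $\kappa$, and
$$h\tau(0)\Lambda^{-5}\le C\kappa.\tag{4.2}$$
In the rest of this section $\kappa$ is fixed and $\varepsilon\to0$. Constants may depend on $\kappa$ but not on $\varepsilon$.

### The profile

Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
$$g_\varepsilon(r)=\vartheta\Big(\frac{r-1}\varepsilon\Big)\vartheta\Big(\frac{1+h-r}\varepsilon\Big)\sin\frac r\varepsilon,\qquad \gamma_\varepsilon(x)=\int_0^{|x|}\rho g_\varepsilon(\rho)\,d\rho,$$
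$$\Phi_0(x)=\sqrt{\kappa/6}\,\sum_{n\in\mathbb Z}(\varepsilon^4\Delta^2\gamma_\varepsilon)(\Lambda^{-n}x).$$
The summands are supported in the disjoint shells $|x|\in\Lambda^nI$. The corresponding $b$ is
$$b(r,t)=\sqrt\kappa\sum_n\Lambda^{-2n}\beta(\Lambda^{-n}r,\Lambda^{-4n}t),\qquad \beta(t)=\varepsilon^4\Delta_5^2e^{-t\varepsilon^4\Delta_5^2}g_\varepsilon.$$

The convolution formula in $\mathbb R^5$ gives $\|(\varepsilon\nabla)^j\beta(t)\|_\infty\le C_j(1+t)^{-1-j/4}$. Summing over $n$,
$$\|(\varepsilon\nabla)^jb(t)\|_\infty\le C_jt^{-1/2-j/4}.\tag{4.3}$$
The sums converge uniformly in $\varepsilon$, locally uniformly in $t>0$.

Next use $|x-\varepsilon y|/\varepsilon=|x|/\varepsilon-y\cdot x/|x|+o(1)$ in the convolution formula. Locally uniformly in $t>0$, and with all $\varepsilon\partial_r$-derivatives, we obtain:

- **(B1)** $\beta\to0$ uniformly outside any neighbourhood of $I$.
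- **(B2)** $b-B(r/\varepsilon,t)\to0$ locally uniformly in the interior of $I$, where $B(\theta,t)=\sqrt\kappa e^{-t}\sin\theta$.

### A commutator estimate

Let $I_1=(\frac34,\frac32)$ and $I_2=(\frac12,2)$. For $0<s<t$, define
$$\mathcal C(t,s)U=e^{-(t-s)\varepsilon^4D^2}(b(s)U)-b(t)U.$$

**Lemma 5.** *We have*
$$\varepsilon^{-1}t^{-1/4}\|\mathcal CU\|+\|\mathcal CU\|_X\le Cs^{-1/2}\|U\|_X.$$
*If $U_\varepsilon$ is bounded in $X$ and tends to $0$ in $L^2_{\rm loc}(0,\infty)$, then*
$$\limsup_{\varepsilon\to0}\big(\varepsilon^{-1}\|\mathcal CU_\varepsilon\|_{L^2(I_1)}+\|(\mathcal CU_\varepsilon)'\|_{L^2(I_1)}\big)\le C(1+t)s^{-1/2}\limsup_{\varepsilon\to0}\|U_\varepsilon'\|_{L^2(I_2)}.$$

*Proof.* Put $\zeta=rU\omega$ and $\delta=\varepsilon(t-s)^{1/4}$. Let $E_\delta$ be the kernel of $e^{-\delta^4\Delta^2}$ in $\mathbb R^3$. Then
$$r\omega\,\mathcal CU=\int E_\delta(y)b(x-y,s)[\zeta(x-y)-\zeta(x)]\,dy+e\zeta,\qquad e=E_\delta*b(s)-b(t).$$
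The gradient of the integral is
$$\int\nabla E_\delta(y)b(x-y,s)[\zeta(x-y)-\zeta(x)]\,dy-(E_\delta*b(s))\nabla\zeta.$$
Both expressions are estimated by $\|\zeta(\cdot-y)-\zeta\|_2\le|y|\|\nabla\zeta\|_2$ and (4.3).

Since $xb(t)=E_\delta*(xb(s))$, we have $xe=(yE_\delta)*b(s)$. It follows that
$$|e|+r|e|/\delta+r|\nabla e|\le Cs^{-1/2}.$$
Hardy's inequality now bounds $e\zeta$, which proves the first estimate.

For the second, use the same formulas on $|x|\in I_1$. The region $|y|>1/4$ contributes $o(1)$, because $E_1$ is Schwartz. The remaining terms involve $\zeta$ only on $|x|\in I_2$. ∎

### The homogenized problem

Choose $\eta\in C_c^\infty(1,2)$ with $\int\eta=1$. Choose $\chi_0\in C_c^\infty(I_2)$ equal to $1$ on $I_1$. For $z\in\mathcal D$ we use the forcing
$$H=\sum_nz^n\Lambda^{-3n}H_0(\Lambda^{-n}r,\Lambda^{-4n}t),\qquad H_0=-\frac{\chi_0(r)}{3Gr^3}\Lambda^4\eta(\Lambda^4t).$$

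For a Floquet solution of (2.4), the dilation $(r,t)\mapsto(\Lambda r,\Lambda^4t)$ multiplies
$$U,\ Y\ \text{ by }z\Lambda^{-3},\qquad W,\ J\ \text{ by }z\Lambda^{-4}.\tag{4.4}$$

A *limit solution* with parameters $(z,\alpha)$ is a pair $(W,Y)$ with the following properties:

- It is supported in $\bigcup_n\Lambda^nI$ and obeys (4.4).
- It satisfies $\|W(t)\|+\|Y(t)/r\|\le C(1+t^{-3/8})$.
- With $U,J$ defined by (2.6), it satisfies on $I$
$$W(t)=\int_0^tK(t,s)J(s)\,ds,\qquad Y(t)=-\frac{k(t)}2\int_0^tU(s)\,ds.\tag{4.5}$$

Write $|||U|||=\sup_{1\le t\le\Lambda^4}\|U(t)\|_X$.

**Lemma 6.** *Consider Floquet solutions of (2.4) along a sequence $\varepsilon\to0$. Assume that $z_\varepsilon\to z$ in $\mathcal D$, that $\alpha_\varepsilon\to\alpha$, and that $|||U_\varepsilon|||$ is bounded.*

1. *Along a subsequence, $(W_\varepsilon,Y_\varepsilon/r)(t)\rightharpoonup(W,Y/r)(t)$ in $L^2(r^4dr)$ for every $t>0$, where $(W,Y)$ is a limit solution.*
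2. *If $\alpha=0$ and $(W,Y)=0$, then $|||U_\varepsilon|||\to0$ along this subsequence.*

*Proof.* We omit the index $\varepsilon$ where no confusion can arise.

*Step 1: bounds.* By (4.4), $\|U(t)\|_X\le C(1+t^{-3/8})$. Scaling also gives $\|v(t)\|\to0$ as $t\to0$. Duhamel's formula from $t=0$ therefore yields
$$v=b\xi+\varepsilon w,\qquad \xi=-\int_0^tU\,ds,\qquad \varepsilon w=-\int_0^t\mathcal C(t,s)U(s)\,ds.$$
By Lemma 5,
$$t^{-1/2}\|\xi\|_X+t^{-1/4}\|w\|+\|\varepsilon w\|_X\le C\int_0^ts^{-1/2}\|U(s)\|_X\,ds.\tag{4.6}$$
The terms of order $1/\varepsilon$ in $W$ cancel:
$$W=b^2\xi'+b\,\varepsilon w'-\varepsilon b'w,\qquad Y=b^2\xi+\varepsilon bw.\tag{4.7}$$
Hence, by (4.3),
$$\|W(t)\|+\|Y(t)/r\|\le Ct^{-1/2}\int_0^ts^{-1/2}\|U(s)\|_X\,ds\le C(1+t^{-3/8}).\tag{4.8}$$

Fix $t>0$. Each term in (4.7) contains a factor $b$ or $\varepsilon b'$. By (B1) and the uniform convergence of the sum defining $b$, we obtain:

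**(L)** $W_\varepsilon(t)$ and $Y_\varepsilon(t)/r$ tend to zero in $L^2$ on compact subsets of $(0,\infty)\setminus\bigcup_n\Lambda^nI$. The upper limits of their norms outside $\bigcup_{|n|\le n_0}\Lambda^nI_1$ tend to zero as $n_0\to\infty$.

*Step 2: the two-scale limit.* We use the compactness theorem of Nguetseng and Allaire [15]. A bounded sequence $f_\varepsilon$ in $L^2(I)$ has a subsequence and a limit $\mathsf f\in L^2(I\times\mathbb T)$ such that
$$\int f_\varepsilon(r)\phi(r,r/\varepsilon)\,dr\to\frac1{2\pi}\iint\mathsf f\phi\,dr\,d\theta$$
for all smooth $\phi$. Here $\mathbb T=\mathbb R/2\pi\mathbb Z$.

In distributions,
$$\xi'_t=-(W+J),\qquad w_t+\varepsilon^4D^2w=-\varepsilon^3\big(D^2(b\xi)-\xi\Delta_5^2b\big).\tag{4.9}$$
The last bracket equals $\sum_{j=1}^4\binom4jb^{(4-j)}\xi^{(j)}$ plus terms $c(r)b^{(i)}\xi^{(j)}$. In these additional terms, either $j\ge1$ and $i+j\le3$, or $j=0$ and $i\le2$.

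Test (4.9) with $\phi(r)e^{ilr/\varepsilon}$, where $\phi\in C_c^\infty(\operatorname{int}I)$ and $l\in\mathbb Z$. Integrate by parts until only $w,\xi,\xi'$ remain. The additional terms are then $O(\varepsilon)$, and all other terms are bounded, locally uniformly in $t>0$.

The pairings of $\xi'$ and $w$ with these test functions are therefore equicontinuous in time. Along a single subsequence, $\xi'(t)$ and $w(t)$ have two-scale limits $\Xi(t)$ and $\mathsf w(t)$ for every $t$. Also $\varepsilon w'$ has the two-scale limit $\mathsf w_\theta$.

The functions $\xi$ are bounded and equicontinuous in $H^1(I)$. So we may assume that $\xi(t)$ converges strongly in $L^2(I)$. By (B2) and (4.7), $Y_\varepsilon$ converges weakly on $I$ to $\frac k2\lim\xi$, and $W_\varepsilon$ has the two-scale limit
$$\mathsf W=B^2\Xi+B\mathsf w_\theta-B_\theta\mathsf w.$$

By (4.4), (4.8) and (L), $W_\varepsilon(t)$ and $Y_\varepsilon(t)/r$ converge weakly on the whole half-line, with limits supported on the shells. By (2.6), $U_\varepsilon(t)$ and $J_\varepsilon(t)$ then converge strongly in $L^2_{\rm loc}$. In particular, the limit $J$ is independent of $\theta$, and the second equation in (4.5) holds.

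Passing to the limit in (4.9) gives
$$\Xi_t=-(\mathsf W+J),\qquad \mathsf w_t+\partial_\theta^4\mathsf w=-\sum_{j=1}^4\binom4j\partial_\theta^{4-j}B\,\partial_\theta^{j-1}\Xi.\tag{4.10}$$
By (4.6), $\Xi$, $\mathsf w$ and $\mathsf w_\theta$ tend to zero in $L^2(I\times\mathbb T)$ as $t\to0$.

*Step 3: identification with the amplifier.* System (4.10) is invariant under $\theta\mapsto-\theta$ and under $(\Xi,\mathsf w)(\theta)\mapsto(\Xi,-\mathsf w)(\theta+\pi)$. Averaging over these symmetries changes neither $J$ nor the $\theta$-mean $W$ of $\mathsf W$. We may therefore assume both symmetries.

Put $\Theta=\int_0^\theta\Xi$, and define $f$ by $\sqrt\kappa e^{-t}f=B\Theta+\mathsf w$. Then (4.10) becomes
$$f_t+(\partial_\theta^4-1)f=-\sin\theta\int_0^\theta(\mathsf W+J),\qquad \mathsf W=k(f_\theta\sin\theta-f\cos\theta).\tag{4.11}$$
By symmetry,
$$f=-Z_0\theta\sin\theta+\sum_{i\ge0}f_i\cos(2i+1)\theta.$$
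Define $Z_j=-2\sum_{i<j}f_i$ for $j\ge1$. The periodic part of $f$ lies in $H^1(\mathbb T)$. Hence $\sup_j|Z_j|$ is bounded in $L^2(I)$ on bounded time intervals, and it tends to zero as $t\to0$.

For finitely supported $Z$, these coordinates mean that
$$f=-\sin\theta\Big(Z_0\theta+\sum_{j\ge1}Z_j\sin2j\theta\Big).$$
In that case $\mathsf W=-k\sin^2\theta\,(X_0+2\sum_{j\ge1}X_j\cos2j\theta)$. Expanding the product,
$$\mathsf W=k(AZ)_0+2k\sum_{j\ge1}j(AZ)_j\cos2j\theta.$$
Each Fourier coefficient involves only finitely many coordinates, so this identity holds in general.

The right side of the first equation in (4.11) thus has coordinates $kAZ+Je_0$. On the left side,
$$(\partial_\theta^4-1)(\theta\sin\theta)=-4\cos\theta,\qquad(\partial_\theta^4-1)\cos(2i+1)\theta=d_i\cos(2i+1)\theta.$$
Since $2f_i=Z_i-Z_{i+1}$ for $i\ge1$, the function $-(\partial_\theta^4-1)f$ has coordinates $NZ$.

Thus $Z$ solves (3.1) with $Z(0)=0$, and $W=k(AZ)_0$. Duhamel's formula gives the first equation in (4.5). This proves part 1.

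*Step 4: strong convergence.* Suppose that $\alpha=0$ and that the limit vanishes. Then $U_\varepsilon(t),J_\varepsilon(t),\xi_\varepsilon(t)$ and $Y_\varepsilon(t)$ tend to zero in $L^2_{\rm loc}$ for every $t$. By (L) and $U'=W+J$,
$$\mathsf e(t):=\limsup\|U_\varepsilon'(t)\|_{L^2(I_2)}=\limsup\|W_\varepsilon(t)\|_{L^2(I_1)}.$$
By (B1), $\limsup_\varepsilon\sup_{I_1}(|b|+\varepsilon|b'|)$ is bounded independently of $t$. Now (4.7), Lemma 5 and the reverse Fatou lemma give
$$\mathsf e(t)\le C(1+t)\int_0^ts^{-1/2}\mathsf e(s)\,ds.$$
Since $\mathsf e(s)\le C(1+s^{-3/8})$, Gronwall's inequality gives $\mathsf e=0$.

By scaling, (L) and (2.5), $\|U_\varepsilon(t)\|_X\to0$ for every $t$. Finally, (2.5), the first inequality in (4.8) and dominated convergence give $|||U_\varepsilon|||\to0$. ∎

## 5. Proof of Theorem 3

Let $\langle\cdot\rangle$ denote the average over $I$. For a limit solution, put
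$$\mathsf a(t)=\langle r^4W+4r^3Y\rangle,\qquad m=\int_0^\infty\mathsf a\,dt.$$

**Lemma 7.** *Let $\kappa$ be large and $|z+4|=2$. Every limit solution satisfies*
$$\Big|m-\frac{\alpha z}{z+4}\Big|\le C\kappa^{-3}|\alpha|,\qquad \langle|W|+|Y|\rangle(t)\le C_\kappa|\alpha|e^{-t/2},$$
*with $C$ absolute. In particular, there is at most one limit solution for each $(z,\alpha)$.*

*Proof.* All constants in this proof are absolute. Define
$$N_1=\int_0^\infty\langle|W|+|Y|\rangle\,dt,\qquad N_\infty=\sup_te^{t/2}\tau(t)\langle|W|+|Y|\rangle,$$
$$[J,U]=\int_0^\infty e^{-t}\tau(t)\langle|J|+|U|\rangle\,dt.$$
By (3.4), the linear map $(J,U)\mapsto(W,Y)$ in (4.5) satisfies
$$N_1\le2N_\infty\le C\kappa^3[J,U].\tag{5.1}$$
For a limit solution the right side is finite.

*The inputs.* On $I$, split (2.6) into the forcing and the contributions of the shells $\Lambda^nI$. By (4.4), a shell with $n<0$ contributes
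$$h(z\Lambda^5)^n\Lambda^{-4n}\mathsf a(\Lambda^{-4n}t)$$
to $\mathcal A$, and nothing to $\mathcal B$. A shell with $n\ge0$ contributes at most
$$Ch(6\Lambda^{-4})^n\langle|W|+|Y|\rangle(\Lambda^{-4n}t)$$
to $|\mathcal A|+|\mathcal B|$.

Using the monotonicity of $\tau$, (3.3) and (4.2), we obtain these bounds.

| Source | Bound on its part of $[J,U]$ |
|---|---|
| shells $n\ge0$ | $ChN_\infty$ |
| shell $n=-1$ | $C\kappa N_1$ |
| shells $n\le-2$ | $C\kappa\Lambda^{-5}N_1$ |
| forcing | $C\kappa\lvert\alpha\rvert$ |

Since $h\kappa^3$ is small, (5.1) gives
$$N_\infty\le C\kappa^4(N_1+|\alpha|).\tag{5.2}$$

*The leading term.* The forcing and the shell $n=-1$ contribute to $J$ the function
$$\Lambda^4\Big[\frac\alpha{Gr^4}\eta-\frac{4h}{5z\Lambda^5r^5}\mathsf a\Big](\Lambda^4t).$$
In its response (4.5), replace $K(t,s)$ by $K(t,0)$. By (3.5), this changes the response in the $N_1$ norm by at most $C\kappa^5\Lambda^{-4}(|\alpha|+N_\infty)$.

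The $Y$-response to these two sources has $N_1$ norm at most $C\kappa(hN_1+|\alpha|/G)$, directly from (4.5). The responses to all other shells are bounded by (5.1) and the table. Using (5.2) and $\Lambda=\kappa^4$, we conclude that on $I$
$$(W,Y)=\Big(\Big[\frac\alpha{r^4}-\frac{4hGm}{5z\Lambda^5r^5}\Big]\frac{K(t,0)}G,\ 0\Big)+\mathcal E,\tag{5.3}$$
where the $N_1$ norm of $\mathcal E$ is at most $C\kappa^{-7}(N_1+|\alpha|)$.

By Lemma 4, $\|K(\cdot,0)\|_{L^1}\le C\kappa^4G$. So (5.3) gives $N_1\le C\kappa^4(|m|+|\alpha|)$.

Now take the moment $m$ of (5.3). Since $h\langle r^{-1}\rangle=\log(1+h)=5\Lambda^5/G$, we find
$$m=\alpha-\frac4zm+O\big(\kappa^{-3}(|m|+|\alpha|)\big).$$
On the circle, $|1+4/z|\ge1/3$. This proves the first bound, and (5.2) then gives the second. ∎

*Proof of Theorem 3.* Fix $\kappa$ so large that Lemma 7 holds with $C\kappa^{-3}\le1$. Suppose that $M=M_\varepsilon$ has no spectrum in $\mathcal D$ along some sequence $\varepsilon\to0$.

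Let $U_\varepsilon(z)$ belong to the Floquet solution with $\alpha=1$. By (2.3), this solution is holomorphic near $\mathcal D$.

First we show that $|||U_\varepsilon(z)|||$ is bounded on $\partial\mathcal D$, uniformly in $\varepsilon$. Otherwise, normalizing gives solutions with $|||U_\varepsilon|||=1$, $\alpha_\varepsilon\to0$ and $z_\varepsilon\to z\in\partial\mathcal D$. Their limit solution is zero by Lemma 7. This contradicts Lemma 6(2).

By Lemmas 6(1) and 7, for each $z\in\partial\mathcal D$ the whole sequence converges to the unique limit solution. For finite $t_1$, Cauchy's theorem gives
$$\oint_{\partial\mathcal D}\int_0^{t_1}\langle r^4W_\varepsilon+4r^3Y_\varepsilon\rangle\,dt\,dz=0.$$
Let $\varepsilon\to0$, using (4.8) and dominated convergence. Then let $t_1\to\infty$, using Lemma 7. We obtain $\oint m\,dz=0$.

On the other hand, $\oint\frac z{z+4}\,dz=-8\pi i$. By Lemma 7 the two integrals differ by at most $4\pi$, a contradiction. Hence $M_\varepsilon$ has an eigenvalue in $\mathcal D$ for all small $\varepsilon$. ∎

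## 6. Proof of Theorem 1

Fix $\Phi_0,\Phi,L,M$ from Theorem 3, rescaled to $\varepsilon=1$. Put $C_*=\sup|\Phi|$ and $\lambda=t^{1/4}$, and take $T\le1$.

### The velocity

Let $\mathcal Vg$ be the solution of (1.2) with $\varpi_m=0$, force $g$ and zero initial data. It vanishes when $g$ is a gradient. For a time-dependent norm write
$$\|g\|_p^*(t)=\|g(t)\|_p+\|g\|_{L^2(0,t;L^p)}.$$

**Lemma 8.** *We have $\|\mathcal Vg(t)\|_{\mathbf V}\le C\|g\|_2^*(t)$. If $g$ is supported in $\operatorname{supp}\chi$, then*
$$\|\mathcal Vg(t)-\mathrm{Pe}\,\mathbb Pg(t)\|_{L^2(\Omega)}\le C\|g\|_1^*(t).$$

*Proof.* By Korn's inequality, $a$ is coercive on $\mathbf V$. This gives the first estimate when $\varpi_c=0$.

For $\varpi_c>0$, split $\mathbf H=\mathbf H_m\oplus\mathbf H'$ orthogonally, where $\mathbf H_m$ consists of the fields vanishing on $\Omega_c$. The splitting decouples (1.2). The $\mathbf H_m$ component of the solution is $\mathrm{Pe}$ times the projection of $g$.

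If $u\in\mathbf H'$, then $u=\nabla p$ on $\Omega_m$, where $p$ has mean zero. For a bounded $H^1$ extension $\tilde p$ of $p$, we have $\|\nabla p\|_{L^2(\Omega_m)}^2=-(u,\nabla\tilde p)_c$. So $(\cdot,\cdot)_c$ is an equivalent inner product on $\mathbf H'$. The $\mathbf H'$ component therefore solves a self-adjoint parabolic equation, and its $\mathbf V$ norm is at most $C\|g\|_{L^2(0,t;L^2)}$.

For the second estimate, write $\mathbb Pg=g-\nabla p=\operatorname{curl}\mathbf A$, with $p=\Delta^{-1}\operatorname{div}g$ and $\mathbf A=\operatorname{curl}(-\Delta)^{-1}g$. Choose $\chi_1\in C_c^\infty(\Omega_m)$ equal to $1$ near $\operatorname{supp}\chi$. Then
$$\operatorname{curl}(\chi_1\mathbf A)=g-\nabla(\chi_1p)+g',\qquad g'=p\nabla\chi_1+\nabla\chi_1\times\mathbf A.$$
Thus $\mathrm{Pe}\operatorname{curl}(\chi_1\mathbf A)=\mathcal V(g+g')$. The kernels are smooth off the diagonal, so both $g'$ and $\operatorname{curl}((1-\chi_1)\mathbf A)$ are bounded in $L^2(\Omega)$ by $C\|g\|_1$. ∎

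### The linear theory

Choose $\sigma\in(0,\frac12)$ so that $\Lambda^\sigma<2$ and the circle $|z|=\Lambda^\sigma$ misses $\operatorname{spec}M$. On $\mathbb R^3$ or $\Omega$, define
$$|y|_t=\sum_{j=0}^3\lambda^{j-3/2}\|\nabla^jy\|_2,$$
$$\|y\|_{\mathcal X}=\sup_{0<t\le T}\lambda^{-\sigma}|y(t)|_t,\qquad \|g\|_{\mathcal Y}=\sup_{0<t\le T}\lambda^{5/2-\sigma}\|g(t)\|_2.$$
The spaces $\mathcal X$ and $\mathcal Y$ consist of functions continuous for $t>0$. Sobolev's inequality gives $\|y\|_\infty+\lambda\|\nabla y\|_\infty\le C|y|_t$.

Let $\mathcal Sg=\int_0^te^{-(t-s)\Delta^2}g(s)\,ds$ on $\mathbb R^3$. Let $\mathcal S_\Omega g$ be the analogous integral of $g|_\Omega$ for the square of the Neumann Laplacian. Both operators map $\mathcal Y$ to $\mathcal X$, by the $(t-s)^{-j/4}$ smoothing estimates. By (2.1), $L$ maps $\mathcal X$ to $\mathcal Y$. These bounds are independent of $T$.

**Lemma 9.** *On $\mathcal Y(\mathbb R^3)$, the operator $1+L\mathcal S$ has a right inverse $\mathcal R$ bounded independently of $T$. It also has a real kernel element $g^*\ne0$ with $\|g^*\|_{\mathcal Y}\le1$.*

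*Proof.* Extend $g\in\mathcal Y$ by zero for $t>T$. For a solution of (2.2), put $\psi_n=\Lambda^{-\sigma n}\psi(\Lambda^n\cdot,\Lambda^{4n})$. By scaling, (2.2) is equivalent to
$$\psi_{n+1}=\Lambda^{-\sigma}M\psi_n+g_n\quad(n\in\mathbb Z),\qquad \sup_n\|g_n\|_2\le C\|g\|_{\mathcal Y},$$
where $g_n$ is the rescaled Duhamel term.

The operator $\Lambda^{-\sigma}M$ has no spectrum on the unit circle. So the recursion has a unique bounded solution: sum over the past on the stable spectral subspace, and over the future on the unstable one. Smoothing gives $\|\psi\|_{\mathcal X}\le C\|g\|_{\mathcal Y}$. By uniqueness, $\psi$ is real if $g$ is real.

Since $\psi(t)\to0$ in $L^2$ as $t\to0$, we have $\psi=\mathcal S(g-L\psi)$. Hence $\mathcal Rg=g-L\psi$ is a right inverse.

Theorem 3 gives a nonzero homogeneous Floquet solution with $|z|\ge2>\Lambda^\sigma$. It belongs to $\mathcal X$. Let $\psi^*$ be its real or imaginary part, chosen nonzero on $(0,T]$. Then $\psi^*=-\mathcal SL\psi^*$, so a multiple of $L\psi^*$ serves as $g^*$. ∎

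### The nonlinear problem

Put $\tilde\Phi=\mathrm{Pe}^{-1/2}\Phi$ and $\varphi_a=\bar\varphi+\chi\tilde\Phi$. We seek a solution in the form
$$\varphi=\varphi_a+y,\qquad u=\mathcal VQ(\varphi,\varphi).$$
Since $\mu\nabla\varphi=Q(\varphi,\varphi)+\nabla F(\varphi)$, equation (1.2) holds. Equation (1.1) becomes
$$y_t+\Delta^2y+L(\chi y)=R(y)\quad\text{in }\Omega,$$
where
$$R(y)=-(\partial_t+\Delta^2)\varphi_a+\Delta F'(\varphi)-\big[u\cdot\nabla\varphi-L(\chi y)\big].$$

**Claim.** *On any fixed ball of $\mathcal X(\Omega)$, the map $R:\mathcal X\to\mathcal Y$ has size and Lipschitz constant $O(T^{\sigma/4})$ as $T\to0$.*

The function $(\partial_t+\Delta^2)\varphi_a=\Delta^2\bar\varphi+[\Delta^2,\chi]\tilde\Phi$ is bounded.

For small $T$, the values of $\varphi$ lie in a compact interval on which $F$ is smooth. By (2.1),
$$\|\Delta F'(\varphi)\|_2\le C(\|\Delta\varphi\|_2+\|\nabla\varphi\|_4^2)\le C\lambda^{-1/2}.$$
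The difference of two such terms is bounded by $C\lambda^{-1/2}|y_1-y_2|_t$.

For the transport term, write
$$Q(\varphi,\varphi)=Q(\chi\tilde\Phi,\chi\tilde\Phi)+q_1+q_2,\qquad q_1=Q(\tilde\Phi,\chi y)+Q(\chi y,\tilde\Phi).$$
The first term is a radial vector field, hence a gradient. By (2.1),
$$\|q_1\|_2\le C\lambda^{-3/2}|y|_t,\qquad \|q_1\|_1\le C\lambda^{-1/2}|y|_t.$$
Apart from $Q(y,y)$, every term of $q_2$ has a bounded factor. That factor is a derivative of $\bar\varphi$, or it involves $\tilde\Phi$ only away from the origin. Thus
$$\|q_2\|_2\le C\lambda^{-3/2}(\lambda+|y|_t^2).$$

Lemma 8 now gives $u=\mathrm{Pe}\,\mathbb Pq_1+u_r$, with $\|u_r\|_2\le C\lambda^{-3/2}(\lambda+\lambda^{2\sigma})$. Since $L(\chi y)=\mathrm{Pe}\,\nabla\tilde\Phi\cdot\mathbb Pq_1$,
$$u\cdot\nabla\varphi-L(\chi y)=\mathrm{Pe}\,\nabla(\varphi-\tilde\Phi)\cdot\mathbb Pq_1+u_r\cdot\nabla\varphi.$$
Here $\|\nabla(\varphi-\tilde\Phi)\|_\infty\le C(1+\lambda^{\sigma-1})$ and $\|\nabla\varphi\|_\infty\le C/\lambda$. So the $L^2$ norm of this expression is at most $C\lambda^{-5/2}(\lambda+\lambda^{2\sigma})$.

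The expression is a polynomial in $y$, and the same estimates apply to differences. This proves the claim.

### The fixed point

For $g\in\mathcal Y(\mathbb R^3)$, put $y=\mathcal S_\Omega g$ and
$$\mathcal N(g)=1_\Omega R(y)+L(\mathcal Sg-\chi y).$$
We have
$$\mathcal Sg-\chi y=(1-\chi)\mathcal Sg+\mathcal S[\Delta^2,\chi](\mathcal Sg-y).$$
The commutator has order three, and the derivatives of $\Phi$ are bounded on $\operatorname{supp}(1-\chi)$. Each fact gains a factor $\lambda$. Hence
$$\|L(\mathcal Sg-\chi y)\|_{\mathcal Y}\le CT^{1/4}\|g\|_{\mathcal Y}.$$

For small $T$ and every $|s|\le1$, the map $g\mapsto sg^*+\mathcal R\mathcal N(g)$ is therefore a contraction of the ball of radius $2$ in $\mathcal Y$. Let $g_s$ be its fixed point and $y_s=\mathcal S_\Omega g_s$. Applying $1+L\mathcal S$ gives
$$g_s+L(\chi y_s)=1_\Omega R(y_s).\tag{6.1}$$
Restricted to $\Omega$, this says that $\varphi_s=\varphi_a+y_s$ solves the system.

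If $y_s=y_{s'}$, then (6.1) gives $g_s=g_{s'}$. The fixed-point equation then gives $(s-s')g^*=0$. So the solutions are pairwise distinct.

We have $\|y_s(t)\|_{H^1}\le C\lambda^{1/2}$. By (2.1) and dominated convergence, $\chi\Phi(t)\to\chi\Phi_0$ in $H^1$. Hence all the solutions attain the stated datum.

Boundedness and (1.4) follow from (2.1), $y_s\in\mathcal X$ and Lemma 8. In particular, $\varphi_s\in L^2_tH^3$, $\mu_s\in L^2_tH^1$ and $\mu_s\nabla\varphi_s\in L^2_tL^2$. Also
$$\partial_t\varphi_s=\operatorname{div}(\nabla\mu_s-\varphi_su_s)\in L^2_t(H^1)'.$$
We may therefore test (1.1) with $\mu_s$ and (1.2) with $u_s$. This gives the energy equality on $[0,T]$:
$$\frac d{dt}\Big(\frac{\varpi_c}2\|u_s\|_{L^2(\Omega_c)}^2+\int_\Omega\tfrac12|\nabla\varphi_s|^2+F(\varphi_s)\Big)+\|\nabla\mu_s\|_2^2+a(u_s,u_s)=0.\qquad∎$$

## 7. Proof of Proposition 2

Let $(\varphi_i,u_i)$, $i=1,2$, be solutions with the same data. Let $\varphi,\mu,u$ denote the differences. Then $\varphi$ has mean zero. Because of the inertia, the energy inequality gives $u_i\in L^\infty_tL^2$.

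Consequently $\partial_t\varphi_i\in L^2_t(H^1)'$. Up to a gradient, the force is $-\varphi_i\nabla\mu_i\in L^1_tL^2$. So the linear energy identities apply to the differences. Put
$$E=\|\nabla\varphi\|_2^2+\varpi_c\|u\|_{L^2(\Omega_c)}^2+\varpi_m\|u\|_{L^2(\Omega_m)}^2,\qquad f=F'(\varphi_1)-F'(\varphi_2).$$
Testing with $-\Delta\varphi$ and $u$ gives
$$\begin{aligned}\tfrac12E'+\|\nabla\Delta\varphi\|_2^2\le{}&\big(\|\nabla f\|_2+\|u_1\|_2\|\varphi\|_\infty+\|\varphi_2\|_\infty\|u\|_2\big)\|\nabla\Delta\varphi\|_2\\&+\big(\|\varphi\|_\infty\|\nabla\mu_1\|_2+\|\varphi_2\|_\infty\|\nabla\mu\|_2\big)\|u\|_2.\end{aligned}$$
We have $\nabla\mu=-\nabla\Delta\varphi+\nabla f$ and, for every $\delta>0$,
$$\|\varphi\|_\infty\le\delta\|\nabla\Delta\varphi\|_2+C_\delta\|\nabla\varphi\|_2,\qquad \|\nabla f\|_2\le C\Big(1+\sum_i\|\varphi_i\|_{H^2}^2\Big)\|\nabla\varphi\|_2.$$
Also $\|\varphi_i\|_{H^2}^2\le C\|\varphi_i\|_{H^1}\|\varphi_i\|_{H^3}$. Young's inequality now gives
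$$E'\le C\big(1+\|\varphi_1\|_{H^3}^2+\|\varphi_2\|_{H^3}^2+\|\nabla\mu_1\|_2^2\big)E.$$
The coefficient is integrable and $E(0)=0$, so $E=0$. ∎
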